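# Gauge fields and Kazhdan groups

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

This paper shows that the finite-dimensional unitary representations of a large class of infinite groups are reproduced exactly by Hermitian-Einstein connections on simply connected algebraic surfaces. The starting point is Buchdahl's comparison [B] of stable bundles on a surface with those on a modification whose exceptional curves have small area. There the area must shrink as the rank and charge grow. The comparison made here, for bundles of least charge on a resolution, uses one metric for all ranks.

The theorems of Narasimhan and Seshadri [NS] and of Donaldson [D] identify irreducible unitary representations of the fundamental group with stable bundles whose Chern classes vanish. They therefore apply only to groups which are fundamental groups of projective manifolds. The main result below (Theorem 6.2) is a correspondence of the same kind in which the group plays no part in the topology of the surface:

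*Let $\Sigma$ be a finite complex of triangles whose links are connected and have second eigenvalue at most $1/500$, and let $\Gamma$ be a finitely presented quotient of $\pi_1(\Sigma)$. There is a simply connected polarised surface $X$, and a unitary bundle $E_{\rm top}$ on $X$, such that for every $n$ the Hermitian-Einstein connections on $E_{\rm top}^{\oplus n}$, modulo gauge, correspond bijectively to ${\rm Hom}(\Gamma,U(n))/U(n)$.*

The correspondence is an equivalence of categories. It accounts for every semi-stable sheaf with the given slope and discriminant, and no bubbling occurs in any rank. The groups concerned have Kazhdan's property (T). They include lattices in $PGL_3(\mathbb Q_p)$ for large $p$, random hyperbolic groups, and Steinberg groups of arbitrary finitely presented algebras over $\mathbb F_p$, again for large $p$. One consequence is a simply connected surface with infinitely many rigid stable bundles of a single slope and discriminant.

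On the projective plane and on Hirzebruch surfaces the existence of stable bundles is governed by explicit numerical rules ([DL], [CH1]). On other surfaces individual moduli spaces can behave badly; see [CH2] and its references, and [V] for the corresponding phenomena in other moduli problems. Those examples treat one Chern character at a time. A group can only be detected by controlling all ranks together.

The proof has two independent halves. The first shows that a semi-stable cellular sheaf of constant rank on $\Sigma$ is a unitary local system. This is a non-linear form of the method of Garland [G], Żuk [Z] and Ballmann–Świątkowski [BS]. Non-linear forms for group actions were given by Wang [W] and Izeki–Nayatani [IN]. The new point here is that no action is given, since the maps of the sheaf are not assumed invertible. The second half (Theorem 6.1) realises the semi-stable representations of any acyclic quiver with rational relations as the semi-stable sheaves with certain Chern characters on a surface. The idea that areas of exceptional curves act as stability parameters for a quiver is due to Kronheimer and Nakajima [KN].

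Notation is fixed in §1, and §2 treats sheaves on $\Sigma$. In §3 a general quiver is replaced by a system of commuting operators, which is turned into a bundle on a surface in §4. An inequality for Chern classes, valid in all ranks, is proved in §5 using Hermitian-Einstein connections. The results are assembled in §6.

## 1. Preliminaries.

Stability of a torsion-free sheaf $E$ on a smooth projective surface always refers to the slope $\mu_H(E)=c_1(E)\cdot H/{\rm rank}\,E$. For ample $H$, Hermitian-Einstein connections modulo gauge correspond to direct sums of stable bundles of equal slope [D]. Bogomolov's inequality $2\,ch_2(E)\le c_1(E)^2/{\rm rank}\,E$ holds for sheaves which are semi-stable with respect to a nef class of positive square ([HL], Theorem 7.3.3).

A *quiver* $Q$ is finite and has no oriented cycles. It may carry relations, each a rational linear combination of parallel paths of positive length. A representation $M$ has dimension vector $(n_x)$ and total dimension $\dim M=\sum n_x$. A *weight* is a rational linear function $\theta=\sum\theta_xn_x$. The representation $M$ is *$\theta$-(semi-)stable* if $\theta(M)=0$ and $\theta(M')<(\le)\;0$ for all proper non-zero subrepresentations $M'$.

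Stability can also be defined using the slope $\mu=\theta/\dim$. Every representation then has a filtration with stable quotients of non-increasing slopes. By King's theorem [K], a stable representation of slope $\mu$ has Hermitian metrics for which
$$\sum_{b\ {\rm from}\ x}b^*b-\sum_{b\ {\rm to}\ x}bb^*=(\theta_x-\mu)\,{\bf 1}\qquad\text{at every vertex }x.\tag{1.1}$$
Rescaling arrows does not change the subrepresentations, so the arrows in (1.1) may be counted with any fixed positive multiplicities.

For a subspace or subrepresentation $W$, let $|W|$ be the smaller of its dimension and its codimension. Constants, including those implied by $O(\cdot)$, never depend on the dimension of a representation or the rank of a sheaf.

## 2. Sheaves on an expanding complex.

Let $\Sigma$ be a finite connected complex which is a union of triangles. Incidences are counted with multiplicity. The link of a vertex is the graph whose vertices are the ends of edges there and whose edges are the corners of triangles there. Call $\Sigma$ *expanding* if each link is connected and the second largest eigenvalue of its simple random walk is at most $\lambda:=1/500$. In that case $\pi_1(\Sigma)$ has property (T), so extensions between its unitary representations split ([BS], [Z]).

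Form a quiver whose vertices are the cells of $\Sigma$. It has an arrow from vertex to edge for each end of an edge, and an arrow from edge to triangle for each side of a triangle. A corner of a triangle $t$ at a vertex $v$ gives arrows
$$v\xrightarrow{a}e\xrightarrow{c}t,\qquad v\xrightarrow{b}f\xrightarrow{d}t,$$
and the relation $ca=db$ is imposed. Representations are cellular sheaves, and those with all arrows invertible are local systems. Nine arrows belong to each triangle. Set
$$\theta:=\sum_t\ \sum_{b\ \text{belonging to}\ t}\big(n_{{\rm source}(b)}-n_{{\rm target}(b)}\big).$$

**Proposition 2.1.** *If $\Sigma$ is expanding, there exists $\eta>0$ with the following property. Suppose that $M$ has constant dimension vector and that $\theta(M')\le\eta|M'|$ for all subrepresentations $M'$. Then $M$ is a local system whose monodromy is conjugate to a unitary representation.*

**Proof:** Call a linear function of the dimension vector *balanced* if it vanishes on constant vectors. To begin with, let $M$ be any stable representation of slope $\mu$, $|\mu|\le1$, with arbitrary dimension vector and total dimension $n$. Write $P\lesssim P'$ if $P\le P'+\ell+O(\mu^2n)$ for a balanced function $\ell$ depending only on $\Sigma$.

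Choose metrics satisfying (1.1), counting each arrow once for every triangle to which it belongs. For an arrow $b$ put $u_b=b^*b-1$ and $u'_b=bb^*-1$. For an edge $e$ let $s_e$ be the sum of $u'_a$ over its two ends. At vertices, edges and triangles respectively, (1.1) becomes
$$\sum_{\text{corners at }v}(u_a+u_b)=-\mu,\qquad\sum_{c\ {\rm from}\ e}(u_c-s_e)=-\mu,\qquad\sum_{c\ {\rm to}\ t}u'_c=\mu.\tag{2.2}$$
At each corner let $D:=ab^*-c^*d$. Using Hilbert–Schmidt norms, define
$$\mathcal A=\sum_{\rm corners}\big(\|u_a\|^2+\|u_b\|^2\big),\qquad\mathcal B=\sum_{\text{sides }c}\|u_c\|^2,\qquad\mathcal D=\sum_{\rm corners}\|D\|^2,$$
and define $\mathcal A',\mathcal B'$ in the same way from the operators $u'$. Since $b^*b$ and $bb^*$ have the same non-zero spectrum,
$$\|u'_b\|^2-\|u_b\|^2=n_{{\rm target}(b)}-n_{{\rm source}(b)}.$$
Hence $\mathcal A'-\mathcal A$ and $\mathcal B'-\mathcal B$ are balanced, and
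$$|\mu|\,n=|\theta(M)|\le\Phi:=\mathcal A+\mathcal A'+\mathcal B+\mathcal B'.\tag{2.3}$$

The relation $ca=db$ gives
$$\|D\|^2={\rm tr}(a^*a\,b^*b)+{\rm tr}(cc^*dd^*)-{\rm tr}(aa^*c^*c)-{\rm tr}(bb^*d^*d),$$
which on expansion is
$$\|D\|^2=\langle u_a,u_b\rangle+\langle u'_c,u'_d\rangle-\big(\langle u'_a,u_c\rangle+\langle u'_b,u_d\rangle\big)+(n_e+n_f-n_v-n_t).$$
Sum this over all corners and use (2.2).

* The function $a\mapsto u_a$ on the vertices of a link has mean $O(\mu)\,{\bf 1}$. By the eigenvalue bound, the first terms sum to at most $\frac\lambda2\mathcal A+O(\mu^2n)$.
* The second terms sum to $-\frac12\mathcal B'+O(\mu^2n)$.
* If $q_e$ sides lie on the edge $e$, the bracketed inner products sum to $\sum_e\langle s_e,q_es_e-\mu\rangle\ge-\mu^2n$.

The remaining terms are balanced, so
$$\mathcal D+\tfrac12\mathcal B'\lesssim\tfrac\lambda2\mathcal A'.\tag{2.4}$$

An estimate in the other direction is needed, with a constant independent of $\Sigma$. By (2.2), $cc^*\le4$ for every side $c$. Therefore $s_e\le4$, and $-1\le u'_b\le5$ for every end $b$. The relation $ca=db$ also gives $cD=du'_b-u'_cd$, whence
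$$(1+u_d)\,u'_b=d^*cD+d^*u'_cd,\qquad\|u'_b\|\le5\|u_d\|+4\|D\|+4\|u'_c\|.$$
The same holds with the two sides of the corner interchanged. Squaring and summing,
$$\mathcal A'\le114\,(\mathcal B+\mathcal B'+\mathcal D).\tag{2.5}$$

Since $114\lambda<1/4$, (2.4) and (2.5) give $\mathcal D+\mathcal B'\lesssim0$, and then $\Phi\lesssim0$. By (2.3) the error term is $O(|\mu|\Phi)$. Thus there exist $\eta\in(0,1]$ and a balanced function $\ell$ such that $\Phi\le\ell$ for every stable representation with $|\mu|\le\eta$.

Now let $M$ be as in the statement. It has a filtration with stable quotients of slopes in $[-\eta,\eta]$. The values of $\ell$ on these quotients sum to $\ell(M)=0$, so $\Phi=0$ for each of them. Each quotient is therefore a unitary local system. So $M$ is a local system, and by property (T) it is their direct sum. ∎

The tolerance $\eta$ allows further relations to be imposed on the group.

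**Proposition 2.6.** *Let $\Gamma$ be a finitely presented quotient of the fundamental group of an expanding complex. There is a quiver with a weight $\theta'$, vanishing on constant vectors, whose $\theta'$-semi-stable representations of constant dimension vector form a category equivalent to that of the finite-dimensional representations of $\Gamma$. All of these are conjugate to unitary representations. The irreducible ones correspond to the $\theta'$-stable objects.*

**Proof:** The kernel of $\pi_1(\Sigma)\to\Gamma$ is normally generated by finitely many closed paths in the graph underlying the quiver of $\Sigma$. For each such path $x_0,x_1,\dots,x_l=x_0$, add a vertex $z$ and arrows $p_i\colon z\to x_i$ ($i$ mod $l$). Require that the arrow joining $x_i$ and $x_{i+1}$ carry one of $p_i,p_{i+1}$ to the other. Set $\theta'=\theta+t\sum_z(n_z-n_{x_0})$ for small rational $t>0$.

Let $M$ be $\theta'$-semi-stable with constant dimension vector, and let $M'$ be a subrepresentation of $M|_\Sigma$. Extend $M'$ to the new vertices, first by zero and then by $\bigcap_ip_i^{-1}M'$. Semi-stability applied to these two extensions gives $\theta(M')\le O(t)|M'|$. So Proposition 2.1 applies when $t$ is small.

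All the $p_i$ from a given $z$ now have the same kernel. If non-zero, this kernel would be a subrepresentation of positive weight. Hence the $p_i$ are isomorphisms, and the monodromy around the path is trivial.

Conversely, a representation of $\Gamma$ gives a representation of the quiver with all arrows invertible. Every term in the definition of $\theta'$ is then non-positive on a subrepresentation. All the terms vanish only on those which come from subrepresentations of $\Gamma$. ∎

**Examples:** **1.** Torsion-free cocompact lattices in $PGL_3(\mathbb Q_p)$ qualify for $p>500^2$, since the links of the building have second eigenvalue $\sqrt p/(p+1)$.

**2.** Random groups in the triangular model, at densities between $1/3$ and $1/2$, qualify with probability tending to one. They are infinite and hyperbolic ([Z], [KK]).

**3.** Let $R$ be a finitely presented $\mathbb F_p$-algebra, $p>500^2$. The Steinberg group $St_6(R)$ is perfect and finitely presented [KM], and it qualifies by the following construction from [EJ] and [KO].

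Divide the six indices into three pairs. For $i$ mod 3, let $G_i$ be generated by the elements $E_{kl}(r)$ with $k$ in the $i$-th pair, $l$ in the next pair, and $r$ equal to $1$ or to a generator of $R$. These elementary abelian groups generate $St_6(R)$, and any two of them generate a group of class at most $2$. Let $P$ be the largest class $2$ quotient of $G_1*G_2*G_3$, and let $P_{ij}=\langle G_i,G_j\rangle\subset P$. Take the elements of $P$ as triangles, the cosets of the $G_i$ as edges, and the cosets of the $P_{ij}$ as vertices.

The fundamental group of this complex is the kernel of the map to $P$ from the amalgam of the $P_{ij}$. It maps onto $St_6(R)$, because that group is perfect and $P$ is nilpotent. In a non-trivial irreducible representation of $P_{ij}$, let $\Pi_i$ be the projection onto the $G_i$-invariants. If $G_i$ and $G_j$ commute there, then $\Pi_i\Pi_j=0$. Otherwise $\Pi_ig\Pi_i=0$ for all $g$ outside a proper subgroup of $G_j$. In both cases $\|\Pi_i\Pi_j\|\le p^{-1/2}$, which is the required bound for the links.

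## 3. Reduction to commuting operators.

An *$N$-cube* is a finite-dimensional vector space graded by $\{0,1\}^N$, together with commuting operators $x_1,\dots,x_N$ of degrees $e_1,\dots,e_N$. Cubes are the representations of a quiver, and they are the objects which the geometry of §4 produces. Any quiver can be reduced to this one by von Staudt's constructions, familiar from universality theorems (cf. [V]). The additional point is that stability can be made to enforce the necessary general position in all dimensions at once.

**Proposition 3.1.** *For any quiver $Q$ and weight $\theta$ there exist a weight $\theta'$ on $N$-cubes, for some $N$, and an exact fully faithful functor $\Psi$ from representations of $Q$ to $N$-cubes. The functor acts on dimension vectors by an injective linear map $\psi$, and the following holds whenever $\theta(d)=0$.*

*The weight $\theta'$ vanishes on $\psi(d)$. The $\theta'$-semi-stable cubes of dimension vector $\psi(d)$ are exactly the cubes $\Psi M$ with $M$ $\theta$-semi-stable of dimension vector $d$. Such a cube is stable if and only if $M$ is.*

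**Proof:** Enlarge $Q$ to $Q^+$ by adding a vertex $x'$ and an arrow $\iota_x\colon x'\to x$ for each vertex $x$. Extend a representation $M$ by taking each $\iota_x$ to be an isomorphism, and set $V=V(M):=\bigoplus_{x\in Q^+}M_x$.

For $f\colon M_x\to M_y$ with $x\ne y$, let $\langle f\rangle=\{m-fm\}\subset V$. Then $\langle0\rangle=M_x$ and $\langle\iota_y^{-1}\rangle=\langle\iota_y\rangle$. If $g\colon M_y\to M_z$ with $x,y,z$ distinct, and $f'\colon M_x\to M_y$, then
$$\langle gf\rangle=\big(\langle f\rangle+\langle g\rangle\big)\cap(M_x+M_z),$$
$$\langle f-f'\rangle=\Big(\big[(\langle f\rangle+\langle\iota_y\rangle)\cap(\langle\iota_y^{-1}f'\rangle+M_y)\big]+M_{y'}\Big)\cap(M_x+M_y).$$

Make a list $U_1,\dots,U_N$ of subspaces. Begin with the $M_x$, and with $\langle a\rangle$ and $M_x+M_y$ for each arrow $a\colon x\to y$ of $Q^+$. Continue with the successive sums and intersections needed to form $\langle f\rangle$ for each relation $f$, after clearing denominators. The dimension of each $U_i$ is a linear function of $d$, whether or not the relations hold. It follows by induction along the list that each $U_i$ is an exact functor of $M$.

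Record the following inclusions:

* the two inclusions arising from each sum or intersection;
* $\langle a\rangle\subset M_x+M_y$ for each arrow $a\colon x\to y$;
* $\langle f\rangle\subset M_x$ for each relation $f$ starting at $x$.

Let $\Psi M$ have $V$ in degree $0$ and $V/U_i$ in degree $e_i$. For each recorded inclusion $U_i\subset U_j$, let it have $V/U_j$ in degree $e_i+e_j$. It is zero in all other degrees. Write $V/U_\chi$ for the space in degree $\chi\neq0$, and $\dim U_\chi=\ell_\chi(d)$. The functor $\Psi$ is exact. It is fully faithful, because a morphism is a linear map on $V$ preserving all the $U_i$.

For $W\subset V$ put $w_x=\dim(W\cap M_x)$, and define
$$\theta_1=\sum_{x\in Q^+}w_x-\dim W,\qquad\theta_2=\sum_a\big(\dim(W\cap\langle a\rangle)-w_{{\rm source}(a)}\big),$$
$$\theta_3=\theta(w)+\sum_{x\in Q}(w_{x'}-w_x),\qquad\theta_4=\sum_\chi\big(\dim(W\cap U_\chi)-\ell_\chi(w)\big).$$
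For small rational $t>0$,
$$\Theta(W):=\theta_1+t\theta_2+t^2\theta_3+t^3\theta_4=\sum_\chi\alpha_\chi\dim(W\cap U_\chi)-\dim W$$
with all $\alpha_\chi>0$. Set $\theta':=\sum\alpha_\chi(n_0-n_\chi)-n_0$. The subcube generated by $W$ has weight $\Theta(W)$, and any other subcube with the same part in degree $0$ has smaller weight. By exactness,
$$\Theta(V(M'))=t^2\theta(M')\qquad\text{for }M'\subset M.\tag{3.2}$$

Consider a $\theta'$-semi-stable cube of dimension vector $\psi(d)$. It is generated by its part $V$ of degree $0$. It is therefore given by subspaces $U_i\subset V$ which have the prescribed dimensions and satisfy the recorded inclusions. Keep the same names for these subspaces. Each $\theta_i$ vanishes at $W=0$ and at $W=V$, so $\theta_i(W)=O(|W|)$. For $t$ small, the inequality $\Theta\le0$ now has three consequences in turn.

(i) For $W=\sum M_x$, $\theta_1$ is the codimension of $W$. Hence $V=\bigoplus M_x$.

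(ii) Suppose that $K:=\langle a\rangle\cap M_y\ne0$ for some arrow $a\colon x\to y$. Order the vertices so that arrows increase, and take $y$ as large as possible. The subspaces attached to arrows starting at or after $y$ are then graphs. Under these arrows $K$ generates a graded subspace $W$ of dimension $O(\dim K)$, with $\theta_1(W)=0$ and $\theta_2(W)\ge\dim K$. This is impossible, so every $\langle a\rangle$ is the graph of a map.

(iii) For $W=\ker\iota_x$ one has $\theta_1=\theta_2=0$ and $\theta_3=\dim W$. Hence each $\iota_x$ is invertible.

The inclusions and dimensions now force the remaining $U_i$ to be the intended sums and intersections, and they force the relations to hold. So the cube is $\Psi M$ for some $M$, and $M$ is $\theta$-semi-stable by (3.2).

Conversely, let $M$ be $\theta$-semi-stable and let $W\subset V(M)$. Put $W_1=\bigoplus(W\cap M_x)$. Let $W_2$ be the representation of $Q^+$ generated by $W_1$, and let $M'$ be its restriction to $Q$. The three numbers
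$$k_1=\dim W/W_1=-\theta_1(W),\qquad k_2=-\theta_2(W_1),\qquad k_3=\dim V(M')/W_2$$
are non-negative, and $\dim W_2/W_1=O(k_2)$ because there are only finitely many paths. Therefore
$$\theta_2(W)\le-k_2+O(k_1),\qquad\theta_3(W)\le\theta(M')-k_3+O(k_1+k_2),\qquad\theta_4(W)=O(k_1+k_2+k_3).$$
For small $t$ this gives $\Theta(W)\le t^2\theta(M')-\frac12(k_1+tk_2+t^2k_3)\le0$. Equality requires $W=V(M')$ and $\theta(M')=0$, which proves the last two assertions. ∎

## 4. Construction of the surface.

Let $\omega=e^{2\pi i/3}$, $\Lambda=\mathbb Z[\omega]^N$ and $T=\mathbb C^N/\Lambda$. Let $G=(\mathbb Z/3)^{N+1}$ have basis $\sigma_0,\dots,\sigma_N$. It acts on $T$, with $\sigma_0$ acting trivially and $\sigma_i$ rotating the $i$-th factor through one third of a turn. The characters of $G$ form a group $\widehat G=\mathbb F_3^{N+1}$ with dual basis $e_0,\dots,e_N$. Choose the direction of rotation so that $d\bar z_i$ has character $-e_i$.

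**Lemma 4.1.** *There is a smooth projective $G$-surface $\widetilde Y$ with an equivariant map to $T$ such that:*

*(a) $\pi_1(\widetilde Y)\to\Lambda$ is an isomorphism;*

*(b) the action is free off a finite set, at each point of which the stabiliser has order $3$ and acts with eigenvalues $\omega,\omega^{-1}$;*

*(c) over each point of $T^G$, every subgroup of order $3$ occurs as a stabiliser.*

**Proof:** Let $\mathbb P$ be the projective space of three copies of the regular representation of $G$. The action on $T\times\mathbb P$ is free outside codimension $3$. For each subgroup $\langle\sigma\rangle$ of order $3$, choose a point $p_\sigma\in\mathbb P$ with exactly that stabiliser.

At $(a,p_\sigma)$, $a\in T^G$, take coordinates in which $\sigma$ is diagonal, with vector of exponents $w$. Each residue mod $3$ occurs at least three times in $w$. Let $u=(1,\dots,1)$, and let $v\equiv u-w$ mod $3$ have entries in $\{1,2,3\}$. Make the toric blowups given by star subdivision at $u$ and then at $v$. Doing this equivariantly at all these points gives a normal projective $G$-variety $Z$.

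The new two-dimensional cones are spanned by $u$ and $v$, or by one of these and a coordinate vector. All are unimodular. The element $\sigma$ fixes the orbit of a unimodular cone exactly when $w$ lies in its span mod $3$. Among the new cones of dimension at most two, this happens only for the cone spanned by $u$ and $v$, where the normal eigenvalues are $\omega,\omega^{-1}$. So there is a smooth invariant open set $Z^\circ\subset Z$, with complement of codimension at least $3$, on which the action is free except along these orbits of codimension two.

The set $Z^\circ$ can be taken to contain the free locus of $T\times\mathbb P$, and it maps to $T$. Hence $\pi_1(Z^\circ)=\Lambda$.

Let $\widetilde Y$ be the inverse image of a general linear section of $Z/G$ of dimension two. It lies in $Z^\circ$, is smooth by Bertini's theorem, and meets each of the special orbits transversally in a non-empty finite set. This gives (b) and (c). Part (a) is the Lefschetz theorem for general linear sections of a smooth variety mapping with finite fibres to projective space ([GM], Part II, §1.2). ∎

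Let $Y=\widetilde Y/G$, let $Y^\circ$ be its smooth locus, and let $\pi\colon X\to Y$ be the minimal resolution. Then $\pi_1(Y^\circ)=\Lambda\rtimes G$.

Let $\Lambda_i$ be the $i$-th factor of $\Lambda$. Call a singular point of $Y$ *marked* if its stabiliser is $\langle\sigma_i\rangle$ for some $i\ge1$. By (c), the elements $\lambda\sigma_i$ with $\lambda\in\Lambda_i$ are, up to conjugacy, the generators of the local fundamental groups at the marked points. The local groups also include $\langle\sigma_0\rangle$, so they generate $\Lambda\rtimes G$. Therefore *$X$ is simply connected*.

**Lemma 4.2.** *Suppose that $\Lambda\rtimes G$ acts unitarily on a Hilbert space, and that no element $\lambda\sigma_i$ with $i\ge1$, $\lambda\in\Lambda_i$ has the eigenvalue $\omega^2$. Then $\Lambda$ acts trivially.*

**Proof:** Consider the spectral measure of $\Lambda_i$. If it charges a set disjoint from its translates under $\sigma_i$, then $\sigma_i$ has all three eigenvalues. So it is carried by the three $\sigma_i$-invariant characters. On a non-zero summand belonging to a non-trivial one of these, the elements $\lambda\sigma_i$ between them have all three eigenvalues. Only the trivial character remains. ∎

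Let $M$ be a finite-dimensional $\widehat G$-graded space with commuting nilpotent operators $x_i$ of degrees $e_i$, $1\le i\le N$. The operator $\bar\partial+\sum x_i\,d\bar z_i$ makes $M\times\widetilde Y$ into an equivariant holomorphic bundle $F(M)$.

**Lemma 4.3.** *The functor $M\mapsto F(M)$ is an exact equivalence onto the category of iterated equivariant extensions of the bundles $\mathcal O\otimes\chi$, $\chi\in\widehat G$.*

**Proof:** On $T$ itself this is the equivariant form of Mukai's description of unipotent bundles [M]. On the groups ${\rm Ext}^k$ between simple objects, the functor induces the isotypic parts of the map $H^k(T,\mathcal O)\to H^k(\widetilde Y,\mathcal O)$. Since $T$ is aspherical, Lemma 4.1(a) and the Hodge decomposition show that this map is bijective for $k\le1$ and injective for $k=2$. The assertion follows from the five lemma by induction on length. ∎

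An $N$-cube is regarded as such a module by placing it in the degrees $\{1\}\times\{0,1\}^N\subset\widehat G$. Every module supported in these degrees is a cube.

## 5. Vector bundles on the resolution.

Let $h$ be the pull-back to $X$ of an ample class on $Y$. Degrees and Chern numbers on $\widetilde Y$ are divided by $|G|$.

Over each singular point of $Y$ lie two $(-2)$-curves $C_1,C_2$. Near them the three characters of the stabiliser determine the tautological line bundles $L_0=\mathcal O,L_1,L_2$, with $L_j\cdot C_k=\delta_{jk}$. The sheaves $\pi_*(L_j\otimes L_k^{-1})$ are reflexive, and the higher direct images vanish ([AV], [KV]).

If $F$ is an equivariant bundle on $\widetilde Y$, let $F^\flat$ be the pull-back to $X$ of its sheaf of invariants, modulo torsion. Near the exceptional curves $F^\flat$ is a sum of the $L_j$, with the multiplicities of the characters in the fibre of $F$. The functor $F\mapsto F^\flat$ is fully faithful. It is exact because exact sequences of equivariant bundles split locally.

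In the other direction, a torsion-free sheaf $E$ on $X$ determines an equivariant bundle $\widehat E$ on $\widetilde Y$ which agrees with $E^{**}$ over $Y^\circ$. Saturated subsheaves of $E$ correspond to saturated equivariant subsheaves of $\widehat E$, with the same $h$-degrees.

At each marked point, single out the exceptional curve belonging to the character $\sigma_i\mapsto\omega^2$. Let $\varphi(E)$ be the sum of the degrees of $E$ on these curves. Define the *excess* of $E$ by
$$e(E):=-2\,ch_2(E)-\tfrac23\sum_Cc_1(E)\cdot C+\tfrac16\varphi(E),$$
where the sum runs over all exceptional curves. The excess is additive in exact sequences. Each summand $L_1$ or $L_2$ makes a local contribution of $-1/3$ to $ch_2$, so
$$e(F^\flat)=-2\,ch_2(F)+\tfrac16\varphi(F^\flat),\qquad\varphi(F^\flat)\ge0.\tag{5.1}$$

The next lemma plays the part of the lower bound in Proposition 2.9 of [B].

**Lemma 5.2.** *For every torsion-free sheaf $E$ on $X$, $e(E)\ge e(\widehat E^\flat)$, with equality only if $E\simeq\widehat E^\flat$.*

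**Proof:** Passing to $E^{**}$ lowers $e$ unless $E$ is locally free, so assume that it is. Then $E$ and $E':=\widehat E^\flat$ agree off the exceptional curves. Let $a_1C_1+a_2C_2$ and $b$ be the contributions of one singular point to $c_1(E')-c_1(E)$ and to $ch_2(E')-ch_2(E)$.

At that point let $n_j\ge0$ be the colength of $\pi_*(E\otimes L_j^{-1})$ in its double dual, plus the length of $R^1\pi_*(E\otimes L_j^{-1})$. The corresponding numbers for $E'$ vanish. Compare $E$ and $E'$ with a common subsheaf, and apply the Riemann–Roch formula to the two quotients. This gives $n_0=b$ and $n_k=b-a_k$ for $k=1,2$.

The point therefore contributes $\frac23(n_0+n_1+n_2)$ to $e(E)-e(E')$. If it is marked, with $C_1$ say singled out, there is a further term $\frac16(n_0-2n_1+n_2)$. In either case the contribution is at least $\frac13\sum n_j$.

If equality holds then all the $n_j$ vanish. Every map $L_j\to E$ defined off the exceptional curves then extends across them. This gives an inclusion $E'\to E$, which is an isomorphism because the Chern characters agree. ∎

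For stable $F$ of slope $\mu$, Bogomolov's inequality bounds (5.1) below only by a negative multiple of $\mu^2\,{\rm rank}\,F$. The term $\varphi$ removes this loss, and this is what makes the result independent of the rank.

**Lemma 5.3.** *There exists $\mu_0>0$ such that every equivariantly stable bundle $F$ on $\widetilde Y$ with $|\mu_h(F)|\le\mu_0$ satisfies $e(F^\flat)\ge0$. Equality is possible only if $F=\mathcal O\otimes\chi$ for some $\chi$.*

**Proof:** Let $F$ have rank $r$ and slope $\mu$. By [D] it has an invariant Hermitian-Einstein connection, with curvature $\Omega$ say. Let $\tau={\rm tr}/r$, measure endomorphisms by $|A|^2=\tau(A^*A)$, and put $\delta:=\|\Omega\|_{L^2}$. If $e(F^\flat)\le0$, then (5.1) and the Chern–Weil formula give
$$\delta^2+\varphi(F^\flat)/r=O(\mu^2).\tag{5.4}$$
If $\mu=0$, the connection is flat and $\varphi=0$, so $F=\mathcal O\otimes\chi$ by Lemma 4.2. It remains to exclude a sequence of bundles, of arbitrary ranks, satisfying (5.4) with $0\ne\mu\to0$. For such a sequence it will be shown that $\mu=o(\delta)$, contradicting (5.4).

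Call $\int|\Omega|$ over a parametrised surface the *flux* through it. The holonomy along a loop changes during a homotopy by at most the flux. Let $f_s$ be a family of diffeomorphisms of $Y^\circ$ parametrised by a ball, with $f_0$ the identity, such that $s\mapsto f_s(y)$ is a submersion for all $y$ in a large compact set. By Fubini's theorem, the mean flux through $f_s(S)$ is $O(\delta)$ for any fixed surface $S$ in that set. So for each bundle in the sequence, one value of $s$ makes the flux $O(\delta)$ through any fixed finite collection of surfaces.

*Holonomy at a marked point.* Identify a neighbourhood of the fixed point in $\widetilde Y$ with a ball in the quaternions, so that the stabiliser acts by left multiplication by $\omega$. For $x\in S^3$, the arc $\rho e^{i\alpha}x$, $0\le\alpha\le2\pi/3$, is a loop $\gamma_{\rho,x}$ in $Y^\circ$. Let $U=U(\rho,x)$ be its holonomy, with the orientation chosen so that $U$ tends to the action of $\sigma_i$ on the fibre as $\rho\to0$.

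Now $U^3$ is the holonomy around a great circle, which bounds a hemisphere in the sphere of radius $\rho$. Let $m(\rho)$ be the mean of $|\Omega|^2$ over that sphere. Averaging over $x$, which acts by right multiplication, gives
$${\rm mean}\,|U^3-1|^2=O\big(\rho^4m(\rho)\big),\qquad{\rm mean}\,|\nabla_\rho U|^2=O\big(\rho^2m(\rho)\big).$$
Let $g\ge0$ be a smooth function on the circle, equal to $1$ near $\omega^2$ and to $0$ near $1$ and $\omega$. Then $|g'(z)|=O(|z^3-1|)$, so
$$|\partial_\rho\,\tau g(U)|=O\big(|U^3-1|\,|\nabla_\rho U|\big).$$
Since $\int\rho^3m(\rho)\,d\rho=O(\delta^2)$, it follows that
$${\rm mean}\ \tau g(U(\rho,x))\le\varphi(F^\flat)/r+O(\delta^2)\longrightarrow0.\tag{5.5}$$

*Holonomy along $\Lambda$.* Fix a finite presentation of $\pi_1(Y^\circ)$. Choose loops for the generators, discs for the relations, and words for the local generators at the marked points. The image under $f_s$ of such a word is homotopic to $f_s(\gamma_{\rho,x})$, and from there to $\gamma_{\rho,x}$ through the loops $f_{ts}(\gamma_{\rho,x})$. Averaged over $s$, and over $(\rho,x)$ in a small fixed open set, both homotopies have flux $O(\delta)$.

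So $s$ can be chosen such that the holonomies of the generators satisfy the relations up to $o(1)$ and, by (5.5), such that $\tau g\to0$ on each marked local generator. Along a subsequence, the normalised traces of all words converge to a positive definite class function on $\Lambda\rtimes G$. In the associated unitary representation, the $\omega^2$-eigenprojections of the marked local generators have trace zero and so vanish. By Lemma 4.2, the holonomy $U_\lambda$ along any fixed word representing $\lambda\in\Lambda$ satisfies $|U_\lambda-1|\to0$.

*The degree.* Since $\pi_1(\widetilde Y)$ is free abelian, $H_2(\widetilde Y)$ is generated by finitely many images of tori, spheres being included as degenerate tori. These can be taken to miss the fixed points. Include them among the chosen surfaces, together with homotopies from their generating loops to words.

Represent one such torus $S$ by a square. Let $W_t$ be the holonomy around the boundary of $[0,t]\times[0,1]$. Then $|W_t-1|$ and $\int|\dot W_t|\,dt$ are both $O(\delta)$, so
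$$\pm\int_S\tau(\Omega)=\int_0^1\tau(W_t^{-1}\dot W_t)\,dt=\tau(W_1-1)+O(\delta^2).$$
Here $W_1=UV(VU)^{-1}$, where $|U-1|$ and $|V-1|$ tend to zero. As $\tau(UV-VU)=0$,
$$|\tau(W_1-1)|=\big|\tau\big((UV-VU)((VU)^{-1}-1)\big)\big|\le|W_1-1|\,|VU-1|=o(\delta).$$
The slope $\mu$ is a fixed linear combination of these integrals, so $\mu=o(\delta)$. ∎

Now let $B$ be a rational combination of the exceptional curves having positive degree on each of them. The class $H=h+\epsilon B$ is ample for small $\epsilon>0$.

**Proposition 5.6.** *For all sufficiently small $\epsilon>0$, every $H$-semi-stable torsion-free sheaf $E$, of any rank, with $|\mu_H(E)|\le\mu_0/2$ satisfies $e(E)\ge0$. If $e(E)=0$, then $E\simeq F(M)^\flat$ for some $M$.*

**Proof:** Filter $E$ by saturated subsheaves with $h$-stable quotients $E_j$, of ranks $r_j$ and non-increasing $h$-slopes $\mu_j$. Put $\beta_j=c_1(E_j)\cdot B/r_j$. Bogomolov's inequality and the Hodge index theorem give constants $c,c'>0$ such that
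$$e(E_j)\ge r_j\big(c\beta_j^2-c'\mu_j^2-c'\big).\tag{5.7}$$
Semi-stability of $E$ gives $\sum_{j\le k}r_j(\mu_j+\epsilon\beta_j-\mu_H(E))\le0$ for each $k$.

Let $J=\{j\mid\mu_j>\mu_0\}$. Summation by parts against the positive non-increasing numbers $\mu_j$ gives
$$\tfrac12\sum_Jr_j\mu_j^2\le\epsilon\sum_Jr_j\mu_j|\beta_j|,\qquad\text{and hence}\qquad\sum_Jr_j\mu_j^2\le4\epsilon^2\sum_Jr_j\beta_j^2.$$
Suppose that $c/(4\epsilon^2)>c'(1+\mu_0^{-2})$. Then (5.7) shows that $\sum_Je(E_j)>0$ unless $J$ is empty. The same argument, applied to quotients, deals with the indices for which $\mu_j<-\mu_0$. For the remaining indices, $e(E_j)\ge0$ by Lemmas 5.2 and 5.3. Thus $e(E)\ge0$.

If $e(E)=0$, every $\widehat E_j$ is of the form $\mathcal O\otimes\chi$. So $\widehat E$ has a filtration whose quotients are subsheaves of finite colength in such bundles, and $-ch_2(\widehat E)$ is a positive multiple of the total colength. Since $e(\widehat E^\flat)\le e(E)=0$, (5.1) shows that this colength is zero and that $e(\widehat E^\flat)=0$. Lemmas 4.3 and 5.2 complete the proof. ∎

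## 6. Structure of moduli spaces.

It remains to choose the areas of the exceptional curves. Given a quiver $Q$ and a weight $\theta$, take $N$, $\Psi$, $\psi$ and $\theta'$ from Proposition 3.1, and let $X$ be the surface of §4. Put $\mathcal L_\chi=(\mathcal O\otimes\chi)^\flat$.

The number $B\cdot\mathcal L_\chi$ is a sum over the singular points. Each term depends only on the restriction of $\chi$ to the stabiliser. It vanishes when that restriction is trivial, and its other two values are the coefficients of $C_1$ and $C_2$ in $B$.

Give both curves over a singular point the coefficient $-1/k$, where $k$ is the number of singular points with the same stabiliser. The resulting class $B_0$ is positive on every exceptional curve. Moreover $B_0\cdot\mathcal L_\chi=-3^N$ for all $\chi\ne0$, since $\chi$ is non-trivial on exactly $3^N$ subgroups of order $3$.

By Fourier expansion, every function on $\widehat G$ is a sum of functions each depending only on the restriction to one subgroup of order $3$. So there is a rational combination $B_1$ of exceptional curves with $B_1\cdot\mathcal L_\chi=\theta'_\chi$ for all $\chi\in\{1\}\times\{0,1\}^N$.

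Fix $B=B_0+\kappa B_1$, with $\kappa>0$ rational and small enough that $B$ is positive on every exceptional curve. Then fix a rational $\epsilon$ small enough for Proposition 5.6, and such that $|\mu_H(\mathcal L_\chi)|\le\mu_0/2$ for all $\chi$. For every cube $K$,
$$\mu_H(F(K)^\flat)=\epsilon\Big(-3^N+\kappa\,\frac{\theta'(K)}{\dim K}\Big),\qquad e(F(K)^\flat)=0.$$

Set $E(M):=F(\Psi M)^\flat$ and $v(d):=\sum_\chi\psi(d)_\chi\,ch(\mathcal L_\chi)$. The classes $ch(\mathcal L_\chi)$ are linearly independent, since the rank and the degrees on the exceptional curves determine the restriction of a representation of $G$ to every cyclic subgroup.

**Theorem 6.1.** *For every quiver $Q$ with rational relations and every weight $\theta$, there exist a simply connected smooth projective surface $X$, an ample class $H$, and an exact fully faithful functor $M\mapsto E(M)$ from representations of $Q$ to holomorphic bundles on $X$. The Chern character of $E(M)$ is an injective linear function $v$ of the dimension vector. For every rational vector $d$ with $\theta(d)=0$:*

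*(a) the $H$-semi-stable torsion-free sheaves with Chern character $v(d)$ are exactly the bundles $E(M)$ with $M$ $\theta$-semi-stable of dimension vector $d$;*

*(b) such a bundle is stable if and only if $M$ is $\theta$-stable;*

*(c) no $H$-semi-stable sheaf has the rank and first Chern class of $v(d)$ and smaller $c_2$.*

**Proof:** Let $E$ be semi-stable with $ch(E)=v(d)$. Then $e(E)=0$ and $|\mu_H(E)|\le\mu_0/2$, so $E\simeq F(K)^\flat$ by Proposition 5.6. By linear independence $K$ has dimension vector $\psi(d)$, and in particular it is a cube. Subcubes give subbundles, so $K$ is $\theta'$-semi-stable, and it is stable if $E$ is. Proposition 3.1 gives $K\simeq\Psi M$ with $M$ as required. A sheaf as in (c) would have negative excess, so none exists.

Conversely, let $M$ be $\theta$-semi-stable. Filter $E(M)$ with torsion-free $H$-stable quotients of non-increasing slopes. Since $E(M)$ is an iterated extension of the $\mathcal L_\chi$, all these slopes lie in $[-\mu_0/2,\mu_0/2]$. The excesses of the quotients are then non-negative and sum to zero, so each vanishes.

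The first quotient, which is a subsheaf of maximal slope, is therefore of the form $F(K')^\flat$. By full faithfulness and exactness, $K'$ is a subcube of $\Psi M$. Hence $\theta'(K')\le0$, and $E(M)$ is semi-stable. If $M$ is stable then so is $\Psi M$. In that case $K'=\Psi M$, and $E(M)$ is stable. ∎

**Theorem 6.2.** *Let $\Gamma$ be a finitely presented quotient of the fundamental group of an expanding complex. There exist a simply connected smooth projective surface $X$, an ample class $H$, and a unitary bundle $E_{\rm top}$ on $X$ with the following properties.*

*1. The $H$-semi-stable torsion-free sheaves with Chern character in $\mathbb Q\cdot ch(E_{\rm top})$ are locally free. They form a category equivalent to that of the finite-dimensional unitary representations of $\Gamma$, with all intertwining maps as morphisms. A representation of dimension $n$ corresponds to a holomorphic structure on $E_{\rm top}^{\oplus n}$, and irreducible representations correspond to stable bundles.*

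*2. For any Kähler metric in the class $H$ and every $n\ge1$, the gauge equivalence classes of Hermitian-Einstein connections on $E_{\rm top}^{\oplus n}$ correspond bijectively to ${\rm Hom}(\Gamma,U(n))/U(n)$. The Uhlenbeck compactification contains no ideal connections.*

**Proof:** Apply Theorem 6.1 to the quiver of Proposition 2.6 and its constant dimension vectors. Let $E_{\rm top}$ underlie the bundle attached to the trivial representation of dimension one. On a simply connected surface a smooth bundle is determined by its Chern character, so the first statement follows.

Every unitary representation is a sum of irreducible ones. Every bundle in the category is therefore a sum of stable bundles of equal slope, and the bijection in the second statement follows from [D]. Ideal connections are excluded by Theorem 6.1(c). ∎

**Corollary 6.3.** *There is a simply connected polarised surface, and a ray of Chern characters, on which stable bundles exist in infinitely many ranks, while each rank contains only finitely many semi-stable sheaves. Any two semi-stable sheaves $E,E'$ on this ray satisfy ${\rm Ext}^1(E,E')=0$.*

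**Proof:** Take $\Gamma$ as in Example 1. An extension between semi-stable sheaves on the ray is again such a sheaf, so it splits by Theorem 6.2. These bundles are thus rigid. Those of a given rank form a bounded family, so they are finite in number. The group $\Gamma$ is infinite and residually finite, so it has infinitely many irreducible representations. Their dimensions must therefore be unbounded. ∎

**Remarks:** **1.** A finitely generated linear group is residually finite. So the ray of Theorem 6.2 contains a second stable bundle if and only if $\Gamma$ has a non-trivial finite quotient. In particular, whether a random hyperbolic group as in Example 2 has such a quotient is an instance of the existence problem for stable bundles on a simply connected surface.

**2.** The theorem is not proved for all Kazhdan groups. I do not know whether $1/500$ can be replaced by any number less than $1/2$, as it can in the linear theory. The surface depends on the group, and the proof of Lemma 5.3 gives no explicit value for $\epsilon$.
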